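\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\Qbar{\overline{\mathbb{Q}}}
\def\Hom{\mathrm{Hom}}
\def\Tr{\mathrm{Tr}}
\def\ord{\mathrm{ord}}
\def\dd{\mathrm{d}}

\numberwithin{equation}{section}

\begin{document}

\title{Small points and differential characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a non-hyperelliptic curve of genus $g$ over $\overline{\mathbb{Q}}$, we bound by a polynomial in $g$ the number of pairs of distinct points whose difference has small N\'eron-Tate height, with finitely many exceptional curves in each genus. This bounds all non-trivial torsion packets of the curve at once. A similar result holds for the varieties $W_d$ in simple jacobians. We use equidistribution to reduce both to a bound in the geometric Mordell-Lang problem which is polynomial in the degree, and in which the dimension of the ambient abelian variety does not appear.
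\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g \geq 2$ over $\Qbar$, and let $J$ be its jacobian. For a principally polarised abelian variety $A$ over $\Qbar$ we write $\hat{h}$ for the N\'eron-Tate height on $A$, and $h(A)$ for the maximum of $1$ and the stable Faltings height of $A$. Two points of $X$ are in the same \emph{torsion packet} if their difference is torsion in $J$. A packet is non-trivial if it has at least two elements.

The Weierstrass points of a hyperelliptic curve lie in one packet. R.~de Jong \cite{dj1} expressed the admissible self-intersection $(\omega,\omega)_a$ of such a curve through their local pairings, with a view to an effective Bogomolov conjecture. Lower bounds for $(\omega,\omega)_a$ are now known for all curves \cite{zh}, \cite{ci}, \cite{dj2}, \cite{wi}, and they lead to bounds for the number of small points that are \emph{polynomial in the genus}. In particular a torsion packet has $O(g^2)$ elements on a non-isotrivial curve over a function field, by N.~Looper, J.~Silverman and R.~Wilms \cite{lsw}, and $O(g^{17/3})$ elements on any curve in characteristic zero, by J.~Yu, X.~Yuan and S.~Zhou \cite{yyz}.

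These counts rest on the Hodge index theorem for arithmetic surfaces, and they concern the curve $X$ itself. Counting the non-trivial packets is already a problem about the surface $X-X$ in $J$. Their number is finite for non-hyperelliptic $X$ by M.~Baker and B.~Poonen \cite{bp}. The theorem of Z.~Gao, T.~Ge and L.~K\"uhne \cite{ggk} bounds it in terms of $g$, but gives no rate of growth. Our aim is to obtain polynomial bounds in dimension greater than one.

\begin{thmA}
There is an absolute constant $c$ with the following property. For each $g \geq 3$ there exist $\varepsilon>0$ and a finite set $E$ of isomorphism classes of curves over $\Qbar$ such that
\[ \# \{ (P,Q) \in X(\Qbar)^2 : P \neq Q, \ \hat{h}(P-Q) \leq \varepsilon \, h(J) \} \leq g^c \]
for every non-hyperelliptic curve $X$ of genus $g$ over $\Qbar$ outside $E$. Moreover, on every non-hyperelliptic complex curve of genus $g$ outside $E$, at most $g^c$ points lie in a non-trivial torsion packet.
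\end{thmA}

In simple abelian varieties we can treat all subvarieties. Degrees are taken with respect to three times the principal polarisation.

\begin{thmB}
For each $d \geq 1$ there is a constant $c$, depending only on $d$, with the following property. Let $g>d$ and $e \geq 1$. There exists $\varepsilon>0$ such that for all but finitely many simple principally polarised abelian varieties $A$ of dimension $g$ over $\Qbar$, the inequality
\[ \# \{ x \in V(\Qbar) : \hat{h}(x) \leq \varepsilon \, h(A) \} \leq (2e)^c \]
holds for every subvariety $V \subset A$ of dimension at most $d$ and degree at most $e$.
\end{thmB}

For example, the variety $W_d$ of effective divisor classes of degree $d<g$ on $X$ has degree at most $(3g)^d$. So if $J$ is simple and not one of the exceptions, each translate of $W_d$ in $J$ contains at most $g^{c'}$ small points, with $c'$ depending only on $d$. One cannot do better than a power of $g$: on a hyperelliptic curve the Weierstrass points give $\binom{2g+2}{d}$ torsion points on a translate of $W_d$.

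Both results come from an estimate in differential algebra, Theorem \ref{main}. It also yields the following, in which there are no exceptions.

\begin{thmC}
For integers $d \geq 1$ and $\lambda \geq 0$ there is a constant $c=c(d,\lambda)$ with the following property. Let $k \subset F$ be algebraically closed fields of characteristic zero, and let $A$ be a projectively embedded abelian variety over $F$ with trivial $F/k$-trace. Let $\Gamma \subset A(F)$ be a subgroup whose image in each simple quotient $B$ of $A$ has rank at most $\lambda \dim B$. Let $V \subset A$ be a subvariety of dimension at most $d$. Then $V \cap \Gamma$ is covered by at most $(2 \deg V)^c$ translates of abelian subvarieties contained in $V$.
\end{thmC}

The method of jet spaces that we use is due to A.~Buium \cite{bu1}, \cite{bu2}, and was refined by E.~Hrushovski and A.~Pillay \cite{hp} and by G.~Binyamini \cite{bi}. The bounds found in this way grow at least exponentially with $\dim A$. Our observation is that the differential equations of $\Gamma$ can be reduced, on $V$, to a system in which the number of unknowns depends only on $d$ and $\lambda$.

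To reach $\Qbar$ we show that an infinite family of counterexamples produces a derivation, for which all the points in question behave like a group of rank at most $2g$. This is why we need $\lambda>0$. The argument compares equidistribution measures for varying polarisations, an idea found in the work of L.~K\"uhne \cite{ku2} and of L.~DeMarco and N.~M.~Mavraki \cite{dm} on elliptic schemes.

The results fall short of a full quantitative Bogomolov theorem. The exponents $c$ are computable but large. We have no explicit value for $\varepsilon$, and we can neither list nor exclude the exceptions in Theorems A and B. Nor do we prove the sharp lower bound for $(\omega,\omega)_a$ conjectured in \cite{zh}, which would extend the formula of \cite{dj1} to an inequality for all curves.

Section \ref{characters} is about differential characters. The main estimate and Theorem~C are proved in Section \ref{mainresult}. In Section \ref{small} we construct the derivation and deduce Theorems A and B. Subvarieties are closed and reduced, and the degree of a subvariety is the sum of the degrees of its irreducible components. The Albanese variety of a variety is that of a smooth projective model.

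\section{Differential characters} \label{characters}

Let $(K,\delta)$ be a differentially closed field of characteristic zero. We first recall the jet spaces of a smooth variety $Y$ over $K$, see \cite{bu3}. These are smooth varieties $\cdots \to J^1Y \to J^0Y=Y$, functorial in $Y$ and compatible with products. They come with maps $\nabla \colon Y(K) \to J^mY(K)$ and with a derivation $D$, extending $\delta$, from functions on $J^mY$ to functions on $J^{m+1}Y$, such that:
\[ (Df)(\nabla p) = \delta ( f(\nabla p) ) \, . \]
The operator $D$ also acts on $1$-forms relative to $K$, commuting with $\dd$. Suppose that $Y$ has \'etale coordinates $x_1,\ldots,x_r$. Let $\partial_i = \partial/\partial x_i$, and let $D_0$ be the extension of $\delta$ to $\mathcal{O}_Y$ that kills the $x_i$. Then $J^mY = Y \times \mathbb{A}^{rm}$, with coordinates $x_i^{(j)} = D^jx_i$ on the second factor, and $Df = D_0f + \sum_i x_i^{(1)} \partial_i f$ for $f \in \mathcal{O}_Y$. For $\theta = \sum_i a_i \, \dd x_i$ we have:
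\begin{equation} \label{leibniz}
D^j \theta = \sum_i \sum_{l=0}^j \binom{j}{l} (D^{j-l} a_i) \, \dd x_i^{(l)} \, .
\end{equation}

Let $B$ be an abelian variety of dimension $b$ over $K$. Then $J^mB$ is a commutative algebraic group, an extension of $B$ by a vector group of dimension $mb$, and $\nabla$ is a homomorphism. Since $\mathrm{Ext}(B,\mathbb{G}_a)$ has dimension $b$ we obtain:
\begin{equation} \label{many}
\dim_K \Hom(J^mB,\mathbb{G}_a) \geq (m-1)b \, .
\end{equation}
The elements of this space are the \emph{characters} of order $\leq m$; they go back to Yu.~Manin \cite{ma}. For $\theta \in \mathrm{H}^0(B,\Omega^1)$ the forms $D^j\theta$ are invariant, by functoriality. By (\ref{leibniz}) and a count of dimensions, each character $\mu$ of order $\leq m$ therefore satisfies:
\begin{equation} \label{dmu}
\dd \mu = \theta_0 + D\theta_1 + \cdots + D^m \theta_m
\end{equation}
with unique $\theta_j \in \mathrm{H}^0(B,\Omega^1)$. We call $\theta_m$ the \emph{symbol} of $\mu$. It vanishes precisely if $\mu$ has order $\leq m-1$. The function $D\mu$ is a character of order $\leq m+1$ with the same symbol.

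We call a subset $\Sigma \subset B(K)$ \emph{$\lambda$-bounded} if for each $m$ the evaluation map $\Hom(J^mB,\mathbb{G}_a) \to K^\Sigma$ has rank at most $\lambda b$. A subgroup of rank at most $\lambda b$ is $\lambda$-bounded. A subgroup of $B(K)$ defined by algebraic differential equations is called \emph{finite-dimensional} if each solution in a differential extension field generates a differential field of finite transcendence degree over $K$.

\begin{lem} \label{symbols}
Let $\Sigma \subset B(K)$ be $\lambda$-bounded. Let $C_m$ be the space of characters of order $\leq m$ that vanish on $\nabla \Sigma$, and let $F_m$ be the space of their symbols. Let $G \subset B(K)$ be the common kernel of all $\mu \circ \nabla$ with $\mu \in \bigcup_m C_m$.
\begin{itemize}
\item[(i)] For $d \geq 1$ and $m=(\lambda+2)d$ we have $\dim F_m \geq \min \{ b,d \}$.
\item[(ii)] For $\ell \geq (\lambda+2)b$ the group $G$ is cut out by $C_\ell$, and it is finite-dimensional.
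\end{itemize}
\end{lem}
\begin{proof}
We have $DC_j \subset C_{j+1}$, hence $F_j \subset F_{j+1}$. Using (\ref{many}) we find:
\[ (m+1) \dim F_m \geq \sum_{j=0}^m \dim F_j = \dim C_m \geq (m-1-\lambda) b \, . \]
So $F_m$ has codimension at most $(\lambda+2)b/(m+1)$ in $\mathrm{H}^0(B,\Omega^1)$. For $m=(\lambda+2)d$ this is less than $b/d$. Thus the codimension is zero if $b \leq d$, and $\dim F_m > d-1$ if $b>d$. This proves (i).

For $\ell \geq (\lambda+2)b$ we get $F_\ell = \mathrm{H}^0(B,\Omega^1)$. It follows that $C_j = C_{j-1} + D^{j-\ell}C_\ell$ for $j>\ell$, so $C_\ell$ cuts out $G$. It also follows that the common kernel of $C_\ell$ in $J^\ell B$ has finite fibers over $J^{\ell-1}B$. Hence all derivatives of a solution are algebraic over those of order less than $\ell$.
\end{proof}

The point of the lemma is that the order $m$ in (i) does not depend on $b$. To use it we need a result of Z.~Ran \cite[Section II]{ra}, which holds over $K$ by the Lefschetz principle.

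\begin{thm}[Ran] \label{ran}
Let $Y$ be an irreducible subvariety of dimension $r \geq 1$ of a simple abelian variety $B$. Then the wedge product of any $r$ linearly independent elements of $\mathrm{H}^0(B,\Omega^1)$ is non-zero at the generic point of $Y$. In particular, no non-zero element of $\mathrm{H}^0(B,\Omega^1)$ restricts to zero on $Y$.
\end{thm}

We also need the differential form of the Mordell-Lang theorem \cite{bu1}, see also \cite{hr} and \cite{pz}.

\begin{thm}[Buium] \label{buium}
Let $A$ be an abelian variety over $K$, and let $G \subset A(K)$ be a finite-dimensional subgroup. Let $Y \subset A$ be an irreducible subvariety in which $Y \cap G$ is Zariski dense, and let $T$ be the identity component of its stabiliser. Then the Albanese variety of $Y/T$ can be defined over the field of constants of $K$.
\end{thm}

\section{Main result} \label{mainresult}

We keep the field $K$. Let $A$ be a projectively embedded abelian variety over $K$. We say that $\Sigma \subset A(K)$ is \emph{$\lambda$-bounded on simple factors} if there is an isogeny $(q_i) \colon A \to \prod_i B_i$, with all $B_i$ simple, such that each $q_i(\Sigma)$ is $\lambda$-bounded.

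\begin{thm} \label{main}
For integers $d \geq 1$ and $\lambda \geq 0$ there is a computable constant $c=c(d,\lambda)$ with the following property. Each $\Sigma \subset A(K)$ that is $\lambda$-bounded on simple factors lies in a finite-dimensional subgroup $G$ such that, for every subvariety $V \subset A$ of dimension at most $d$, the Zariski closure of $V \cap G$ has degree at most $(2 \deg V)^c$.
\end{thm}

We begin with two lemmas. The first is essentially the estimate of \cite{hp}.

\begin{lem} \label{bezout}
Let $\mathcal{D}$ be a derivation of $K[z_1,\ldots,z_n]$ extending $\delta$, and let $Z \subset \mathbb{A}^n$ be a subvariety. Assume that $Z$ and all $\mathcal{D}z_i$ have degree at most $N \geq 1$. Put:
\[ Z^\sharp = \{ p \in Z(K) : \delta p_i = (\mathcal{D}z_i)(p) \text{ for all } i \} \, . \]
Then the Zariski closure of $Z^\sharp$ has degree at most $(2N)^{2^{n+1}}$.
\end{lem}
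\begin{proof}
Let $W$ be an irreducible component of $Z$. If $\mathcal{D}$ preserves the ideal of $W$, then $W^\sharp$ is dense in $W$ because $K$ is differentially closed, and we keep $W$.

Suppose that it does not. By projecting $W$ onto hypersurfaces one sees that its ideal is generated, at the generic point, by polynomials of degree at most $\deg W$. So there is such a polynomial $f$ for which $\mathcal{D}f$ does not vanish on $W$. For $p \in W^\sharp$ we have $(\mathcal{D}f)(p) = \delta(f(p)) = 0$. We may thus replace $W$ by $W \cap \{ \mathcal{D}f=0 \}$, which has smaller dimension, and degree at most $\deg W (\deg W + N)$.

Doing this for all components replaces a bound $N' \geq N$ for $\deg Z$ by $2N'^2$. After $n+1$ rounds every remaining component is kept.
\end{proof}

Next let $Y \subset A$ be irreducible, of dimension $r \geq 1$ and degree $e$, with normalisation $\tilde{Y}$. A general linear projection gives a finite map $\pi \colon Y \to \mathbb{P}^r$ of degree $e$. Let $x=(x_1,\ldots,x_r)$ be affine coordinates on $\mathbb{P}^r$. One more general linear form gives a generator $y$ of $K(Y)$ over $K(x)$, integral over $K[x]$. The discriminant $\Delta = \det ( \Tr \, y^{i+j} )_{0 \leq i,j<e}$ is a non-zero polynomial in $x$ of degree at most $e(e-1)$.

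Let $H$ be the pullback to $\tilde{Y}$ of the sum of the hyperplane at infinity and the zero divisor of $\Delta$. The complement $U$ of $H$ in $\tilde{Y}$ is \'etale over $\mathbb{A}^r$, and its coordinate ring is generated by $x$, $y$ and $z=1/\Delta$. Put $M_t = \mathrm{H}^0(\tilde{Y},\mathcal{O}(tH))$. Note that $x_i,y,z \in M_1$.

\begin{lem} \label{poles}
The following hold for each $t \geq 0$:
\begin{itemize}
\item[(i)] the derivations $D_0$ and $\partial_i$ map $M_t$ into $M_{t+1}$;
\item[(ii)] each $\theta \in \mathrm{H}^0(A,\Omega^1)$ restricts to a form $\sum_i a_i \, \dd x_i$ with $a_i \in M_1$;
\item[(iii)] if $f \in \mathcal{O}(U)$ and all $\partial_i f$ lie in $M_t$, then $f \in M_{t+1}$;
\item[(iv)] each $f \in M_t$ is a polynomial in $x,y,z$ of degree at most $(2t+5)e^2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $E$ be a component of $H$. Let $R$ be the local ring of $\mathbb{P}^r$ at the generic point of its image, with uniformizer $\varpi$, and let $\xi$ be a derivation of $R$. As the residue characteristic is zero, the local ring of $E$ is obtained from $R$, up to \'etale extensions, by extracting a root of $\varpi$. It follows that:
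\begin{equation} \label{order}
\ord_E ( \varpi \, \xi f ) \geq \ord_E (f)
\end{equation}
for all $f \in K(Y)^\times$, with equality if $\xi \varpi$ is a unit and $\ord_E(f) \neq 0$. The derivations $D_0$ and $\partial_i$ are regular on $\mathbb{P}^r$, so (i) follows. Further $\varpi \partial_i$ is a regular vector field at the generic point of $E$, and contracting it with $\theta$ gives (ii).

For (iii), suppose that $f$ has a pole along $E$. If $E$ lies over $\mathbb{A}^r$ then some $\partial_i \varpi$ is a unit, and $\ord_E(f) \geq \ord_E(\partial_i f)$. If $E$ lies at infinity, take $\varpi = 1/x_1$ and $\xi = x_1 \sum_i x_i \partial_i$. Then $\xi$ preserves $R$ and $\xi \varpi=-1$, so that $\ord_E(f) = \ord_E ( \sum_i x_i \partial_i f )$. In both cases the pole is as claimed.

For (iv), write $\Delta^t f = \sum_{j<e} c_j y^j$ with $c_j \in K(x)$. The function $\Delta^t f$ is integral over $K[x]$. By considering poles at infinity we see that, for $i,j<e$, the traces $\Tr(y^i \Delta^t f)$ and $\Tr(y^{i+j})$ are polynomials of degree at most $e+te^2$ and $2e$, respectively. By Cramer's rule $\Delta c_j$ is a polynomial of degree at most $2e^2+e+te^2$. Now use $f = z^{t+1} \sum_j (\Delta c_j) y^j$.
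\end{proof}

Let $P_t$ be the space of polynomials of degree at most $t$ in the $x_i^{(j)}$, $j \geq 1$, with coefficients in $M_t$. By Lemma \ref{poles}(i) we have $DP_t \subset P_{t+1}$. Let $\mu$ be a character of order $\leq \ell$ of a quotient of $A$, pulled back to $J^\ell U$. By (\ref{leibniz}), (\ref{dmu}) and Lemma \ref{poles}(ii), all its partial derivatives lie in $P_{\ell+1}$. Applying Lemma \ref{poles}(iii) to the coefficient of the monomial $1$, we conclude that:
\begin{equation} \label{degmu}
\mu \in P_{\ell+2} \, .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C_{j,i}$, $F_{j,i}$ and $G_i$ be the objects associated to $q_i(\Sigma)$ in Lemma \ref{symbols}, and put $G = \bigcap_i q_i^{-1}(G_i)$. This is a finite-dimensional subgroup containing $\Sigma$. Put $m=(\lambda+2)d$.

Let $Y \subset A$ be irreducible of dimension $1 \leq r \leq d$ and degree $e$. We call a quantity \emph{moderate} if it is at most a power of $2e$ with a computable exponent depending only on $d$ and $\lambda$. We will find a proper subvariety $Y' \subset Y$ of moderate degree, and a set between $(Y \setminus Y') \cap G$ and $Y \cap G$ whose Zariski closure has moderate degree. The theorem follows from this by induction on the dimension.

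We may assume that $Y$ meets $G$. If $q_i$ is constant on $Y$, then $q_i(Y) \subset G_i$ and the index $i$ imposes no condition. We discard these indices. For the others, $\mathrm{H}^0(B_i,\Omega^1)$ injects into $M_1^r$ by Theorem \ref{ran} and Lemma \ref{poles}(ii). So $\dim B_i$ is moderate by Lemma \ref{poles}(iv). By Lemma \ref{symbols}(ii) there is a moderate $\ell \geq m$ such that $Y \cap G$ is cut out by the spaces $C_{\ell,i}$.

We first solve for the derivatives of order $m$. By Lemma \ref{symbols}(i) we have $\dim F_{m,i} \geq \dim q_i(Y)$. By Theorem \ref{ran} the space $F_{m,i}$ therefore spans the cotangent space of $q_i(Y)$ at its generic point. As $Y \to \prod_i B_i$ is finite, the $F_{m,i}$ together span the generic cotangent space of $Y$. Choose $\mu_1,\ldots,\mu_r \in \bigcup_i C_{m,i}$ whose symbols $\sum_l a_{jl} \, \dd x_l$ form a basis of it. By (\ref{leibniz}) and (\ref{dmu}) we have on $J^mU$:
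\begin{equation} \label{top}
\mu_j = \sum_{l=1}^r a_{jl} \, x_l^{(m)} + \rho_j \, ,
\end{equation}
with $\rho_j$ a function on $J^{m-1}U$.

Put $\vartheta = \det(a_{jl}) \in M_r$, let $U' \subset U$ be the locus where $\vartheta \neq 0$, and let $Y'$ be the image of $\tilde{Y} \setminus U'$ in $Y$. The set $\tilde{Y} \setminus U'$ is the support of the effective divisor $\mathrm{div}(\vartheta) + (r+1)H$. Hence $\deg Y' \leq (r+1)e^3$. With $w = 1/\vartheta$, the functions:
\[ x_l \, , \quad y \, , \quad z \, , \quad w \, , \quad x_l^{(j)} \qquad (1 \leq l \leq r, \ 1 \leq j<m) \]
embed $J^{m-1}U'$ as a subvariety of $\mathbb{A}^n$, where $n=rm+3$, given by equations of moderate degree. The number $n$ is bounded in terms of $d$ and $\lambda$.

By (\ref{top}), the equations $\mu_1=\cdots=\mu_r=0$ are equivalent over $U'$ to equations $x_l^{(m)} = R_l$. By (\ref{degmu}) and Lemma \ref{poles}(iv) the $R_l$ are represented by polynomials on $\mathbb{A}^n$ of moderate degree. As $m \geq 2$, the same holds for $Dy$, $Dz$ and $Dw = -w^2 D\vartheta$. Define a derivation $\mathcal{D}$ of the polynomial ring, extending $\delta$, as follows. It sends $y,z,w$ to the polynomials representing $Dy,Dz,Dw$, it sends $x_l^{(j)}$ to $x_l^{(j+1)}$ for $0 \leq j<m-1$, and it sends $x_l^{(m-1)}$ to $R_l$. Then $(J^{m-1}U')^\sharp$ consists of the $\nabla p$ for those $p \in U'(K)$ at which $\mu_1,\ldots,\mu_r$ vanish.

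We now impose the remaining equations. At a point $\nabla p$ as above, $\delta^j(x_l(p))$ is the value of the polynomial $\mathcal{D}^j x_l$. The degree of this polynomial grows at most linearly with $j$, and is moderate for $j \leq \ell$. In each $\mu \in \bigcup_i C_{\ell,i}$ substitute $\mathcal{D}^j x_l$ for $x_l^{(j)}$. By (\ref{degmu}) the result is represented by a polynomial on $\mathbb{A}^n$ of moderate degree. Let $Z \subset J^{m-1}U'$ be the common zero set of all these polynomials. A subvariety of $\mathbb{A}^n$ defined by any number of equations of degree at most $N$ has degree at most $N^n$. So $Z$ has moderate degree, and by Lemma \ref{bezout} so has the Zariski closure of $Z^\sharp$.

The image of $Z^\sharp$ in $Y$ lies between $(Y \setminus Y') \cap G$ and $Y \cap G$. Let $W$ be a component of the closure of $Z^\sharp$, and let $W_1$ be the closure of its image in $Y$. Then $\pi(W_1)$ is the closure of a coordinate projection of $W$. As the fibers of $\pi$ have at most $e$ points we get:
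\[ \deg W_1 \leq e \deg \pi(W_1) \leq e \deg W \, , \]
and this completes the proof.
\end{proof}

Let $k$ be algebraically closed of characteristic zero, and let $F$ be an algebraic closure of $k(t_1,\ldots,t_s)$. Choose $\gamma_1,\ldots,\gamma_s \in k$ linearly independent over $\mathbb{Q}$. The derivation $\sum_i \gamma_i t_i \, \partial/\partial t_i$ of $F$ has field of constants $k$. Taking a differential closure, we embed $F$ in a field $K$ as above with constants $k$.

\begin{proof}[Proof of Theorem C]
As $\Gamma$ has finite rank we may assume that $F$ has finite transcendence degree over $k$. Embed $F$ in $K$ as just explained, and apply Theorem~\ref{main} with $\Sigma=\Gamma$. Let $Y$ be one of the at most $(2 \deg V)^c$ components of the closure of $V \cap G$, and let $T$ be the identity component of its stabiliser. If $Y/T$ were not a point, Theorem \ref{buium} would give a non-zero homomorphism from an abelian variety over $k$ to $A/T$. This is impossible since the trace is trivial. So $Y$ is a translate of $T$. If it meets $\Gamma$, it is defined over $F$.
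\end{proof}

In the next statement the abelian variety is allowed to have constant factors.

\begin{cor} \label{finite}
Let $A$ be an abelian variety over $K$ that cannot be defined over the constants, and let $V \subset A$ be a subvariety of dimension at most $d$. Assume that:
\begin{itemize}
\item[(a)] $A$ is simple and $V \neq A$; or
\item[(b)] $A$ is the jacobian of a non-hyperelliptic curve $X$ of genus at least $3$, and $V=X-X$.
\end{itemize}
Then each subset of $V(K)$ that is $\lambda$-bounded on simple factors has at most $(2 \deg V)^{c(d,\lambda)}$ elements.
\end{cor}
\begin{proof}
Let $Y \subset V$ be irreducible of positive dimension. We claim that $Y$ has finite stabiliser and that its Albanese variety surjects onto $A$. In case (a) this is clear. In case (b) the difference map $X \times X \to A$ is injective outside the diagonal, which it contracts. So $Y$ is birational to $X \times X$ or to a curve that dominates $X$. In particular $Y$ is of general type and dominates $X$, and the claim follows.

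A quotient of an abelian variety defined over the constants is itself defined over the constants. So by Theorem \ref{buium}, the intersection of $V$ with any finite-dimensional subgroup is finite. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
The rank condition is automatic for rational points over function fields. Let $C$ be a complex curve of genus $\gamma$, and let $A$ be a geometrically simple non-isotrivial abelian variety over $\mathbb{C}(C)$ with at most $s$ places of bad reduction. By the Ogg-Shafarevich bound its Mordell-Weil rank is at most $(4\gamma+2s) \dim A$. So a proper subvariety $V$ has at most $(2 \deg V)^c$ rational points, where $c$ depends only on $\dim V$, $\gamma$ and $s$.
\end{remark}

\section{Small points and Betti forms} \label{small}

In this section we pass to number fields. Let $\mathcal{B} \to S$ be an abelian scheme of relative dimension $b$ over a smooth irreducible quasi-projective variety over $\Qbar$. Let $L$ be a symmetric, rigidified and relatively ample line bundle on $\mathcal{B}$, and let $\nu$ be a section. Locally on $S(\mathbb{C})$, write a logarithm of $\nu$ as a real combination of a basis of periods. The coefficients form the \emph{Betti map} $\beta$, with values in $\mathbb{R}^{2b}$. The \emph{Betti form} $\Omega$ of $(L,\nu)$ is a closed semipositive $(1,1)$-form on $S(\mathbb{C})$. On a real tangent vector $v$ it satisfies:
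\begin{equation} \label{betti}
\Omega(v,\sqrt{-1}\,v) = \| \dd \beta(v) \|^2 \, ,
\end{equation}
where the norm is the one that $L$ defines on the real homology of the fiber. We refer to \cite[Section 2]{dgh} for these facts.

A sequence in $S(\Qbar)$ is \emph{generic} if each proper subvariety contains only finitely many of its terms. We use the following two results, from \cite{dgh} and \cite{ku1} respectively; both are also proved in \cite[Chapter 6]{yz}.

\begin{thm}[Dimitrov-Gao-Habegger, K\"uhne, Yuan-Zhang] \label{equi}
Let $n = \dim S$, and assume that $\Omega^n$ is not identically zero.
\begin{itemize}
\item[(i)] Let $h_S$ be the Weil height given by a projective immersion of $S$. There exist $c_1>0$ and $c_2$ such that $\hat{h}_L(\nu(s)) \geq c_1 h_S(s) - c_2$ for all algebraic points $s$ of a dense open subset of $S$.
\item[(ii)] Let $(s_j)$ be a generic sequence with $\hat{h}_L(\nu(s_j)) \to 0$. Then the Galois orbits of the $s_j$, over a number field of definition of the data, equidistribute in $S(\mathbb{C})$ to the probability measure proportional to $\Omega^n$.
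\end{itemize}
\end{thm}

Now let $\mathcal{A} \to M$ be a principally polarised abelian scheme over a quasi-projective scheme over $\Qbar$, whose classifying map to moduli is quasi-finite. Let $\mathcal{A}^N$ be its $N$-th fiber power. For a point of $\mathcal{A}^N$ we denote by $\hat{h}$ the sum of the heights of its coordinates.

\begin{prop} \label{derivation}
Let $(p_j)$ be a sequence in $\mathcal{A}^N(\Qbar)$, lying over pairwise distinct points $m_j$ of $M$, such that $\hat{h}(p_j)/h(\mathcal{A}_{m_j}) \to 0$. Then there exist an irreducible subvariety $S \subset \mathcal{A}^N$ in which a subsequence is dense, a differentially closed field $K$ with constants $\mathbb{C}$, and a point $(A,\nu_1,\ldots,\nu_N)$ of $S(K)$ above the generic point, such that:
\begin{itemize}
\item[(i)] $A$ cannot be defined over the constants;
\item[(ii)] the set $\{ \nu_1,\ldots,\nu_N \}$ is $2$-bounded on simple factors.
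\end{itemize}
\end{prop}
\begin{proof}
Pass to a subsequence whose Zariski closure $S$ is minimal. Then $S$ is irreducible, the sequence is generic in $S$, and $S \to M$ is not constant. Put $n=\dim S$. We replace $S$ by a connected finite \'etale cover of a smooth open subset, and lift the sequence. We can then assume that there is an isogeny $(q_i) \colon \mathcal{A}_S \to \prod_i \mathcal{B}_i$, where each $\mathcal{B}_i$ is polarised and has geometrically simple generic fiber, of dimension $b_i$ say. Let $\nu_1,\ldots,\nu_N$ be the tautological sections, and let $\beta_{ia}$ be the Betti map of $q_i(\nu_a)$.

For a tuple $Q=(Q_i)$ of real symmetric $N \times N$ matrices, define a real $(1,1)$-form $\Omega_Q$ on $S(\mathbb{C})$ by:
\begin{equation} \label{omegaQ}
\Omega_Q(v,\sqrt{-1}\,v) = \sum_i \sum_{a,a'} (Q_i)_{aa'} \, \langle \dd \beta_{ia}(v), \dd \beta_{ia'}(v) \rangle \, .
\end{equation}
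Suppose that the $Q_i$ are rational and positive definite. Then by (\ref{betti}), a positive multiple of $\Omega_Q$ is the Betti form of the section $(q_i(\nu_a))$ of $\prod_i \mathcal{B}_i^N$, for a symmetric relatively ample line bundle $L_Q$. The height for $L_Q$ is at most a constant times $\hat{h}$. By linearity, $\Omega_Q$ is closed for all $Q$. We write $\Omega$ for the form given by the identity matrices.

Our first claim is that there exist a point $s \in S(\mathbb{C})$ lying in no proper subvariety defined over $\Qbar$, a tangent vector $v$ at $s$ with non-zero image in $M$, and subspaces $W_i \subset \mathbb{R}^N$ of codimension at most $2b_i$, with the following property. If $Q_i$ is the orthogonal projection onto $W_i$, then $\Omega_Q$ has constant rank near $s$ and has $v$ in its kernel.

Suppose that $\Omega^n=0$. Take $W_i=\mathbb{R}^N$, choose $s$ in the open set where $\Omega$ has maximal rank, and let $v$ be a non-zero vector in the kernel. As $\Omega$ is positive along the fibers of $\mathcal{A}^N \to M$, the image of $v$ in $M$ is non-zero.

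Suppose next that $\Omega^n \neq 0$. By the comparison of the Faltings height with a moduli height, $h(\mathcal{A}_{m_j})$ is at most a constant times $1+h_S(p_j)$. Theorem \ref{equi}(i) and our hypothesis now show that $h_S(p_j)$ is bounded. Hence $\hat{h}(p_j) \to 0$. We can thus apply Theorem \ref{equi}(ii) to all the $L_Q$ with one and the same sequence. It follows that $\Omega_Q^n$ is a constant multiple of $\Omega^n$ for all rational positive definite $Q$. At each point where $\Omega$ is positive, $\Omega_Q^n/\Omega^n$ is a polynomial in $Q$, and we conclude that this polynomial does not depend on the point. In particular, for each real $Q$ the characteristic polynomial of $\Omega_Q$ with respect to $\Omega$ does not depend on the point. So $\Omega_Q$ has constant rank on the open set where $\Omega$ is positive. Choose $s$ in this open set, outside the countably many proper subvarieties over $\Qbar$, and choose any $v$ with non-zero image in $M$. Put:
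\[ W_i = \Big\{ w \in \mathbb{R}^N : \sum_a w_a \, \dd \beta_{ia}(v) = 0 \Big\} \, . \]
This has codimension at most $2b_i$. The resulting $\Omega_Q$ is semipositive, so $v$ lies in its kernel by (\ref{omegaQ}). The claim is proved.

The kernel of a closed real $(1,1)$-form of constant rank is integrable, and its leaves are complex submanifolds. So there is a holomorphic disc through $s$, tangent to $v$, on which $\Omega_Q$ vanishes. By (\ref{omegaQ}) we have on this disc:
\begin{equation} \label{flat}
\sum_a w_a \beta_{ia} \ \text{ is constant, for all } i \text{ and all } w \in W_i \, .
\end{equation}
Let $F$ be the field of meromorphic functions on the disc, with $\delta=\dd/\dd t$, and let $K$ be a differential closure of $F$. The disc defines a point $(A,\nu_1,\ldots,\nu_N)$ of $S(F)$. By the choice of $s$ it lies above the generic point, so the corresponding fibers $B_i$ are simple over $K$. The moduli point of $A$ is not constant along the disc. As every polarisation of a constant abelian variety is constant, (i) holds.

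For (ii), fix $i$ and let $\mu$ be a character of $B_i$ defined over $F$; such characters span all characters over $K$. Write $\dd \mu$ as in (\ref{dmu}), and let $u$ be a holomorphic section of the Lie algebra of $\mathcal{B}_i$ over the disc. Integrating $\dd \mu$ along the path $\tau \mapsto \nabla \exp(\tau u)$, $0 \leq \tau \leq 1$, we obtain Manin's formula:
\[ \mu(\nabla \exp u) = \sum_j \delta^j \langle \theta_j, u \rangle \, . \]
The right hand side is $\mathbb{C}$-linear in $u$, and the left hand side vanishes if $u$ is a period. Let $u_a$ be a logarithm of $q_i(\nu_a)$, and let $w \in W_i$. By (\ref{flat}) the section $\sum_a w_a u_a$ is a combination of periods with constant coefficients. Hence:
\[ \sum_a w_a \, \mu(\nabla q_i(\nu_a)) = 0 \, . \]
The evaluation map therefore takes its values in $W_i^\perp \otimes K$, which has dimension at most $2b_i$.
\end{proof}

\begin{proof}[Proof of Theorem B]
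Take $c=c(d,2)$, and let $N$ be the least integer greater than $(2e)^c$. Suppose that the statement fails for $g$ and $e$. Then there are pairwise non-isomorphic simple principally polarised $A_j$, each with $N$ distinct points of height at most $h(A_j)/j$ that lie on a subvariety of dimension at most $d$ and degree at most $e$. Apply Proposition \ref{derivation} to the universal abelian scheme with level~$3$ structure.

By the existence of Chow varieties, it is a constructible condition on $\mathcal{A}^N$ that the $N$ points are distinct and lie on such a subvariety. So this condition holds at the generic point of $S$. Also $A$ is simple, since otherwise all fibers over a dense open subset of $S$ would be non-simple. Corollary \ref{finite}(a) now gives $N \leq (2e)^c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
For non-hyperelliptic $X$, the pairs $P \neq Q$ correspond bijectively to the non-zero points of $X-X$. By the Poincar\'e formula this surface has degree $18g(g-1)$, and twice this is at most $g^6$. Take $c=6\,c(2,2)$, and let $N$ be the least integer greater than $g^c$.

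If the first statement fails, there are pairwise non-isomorphic non-hyperelliptic curves $X_j$, with jacobians $J_j$, each with $N$ distinct points of height at most $h(J_j)/j$ on $X_j-X_j$. Apply Proposition \ref{derivation} to the universal jacobian over the moduli scheme of non-hyperelliptic curves with level~$3$ structure. We obtain a non-hyperelliptic curve $X$ over $K$, whose jacobian cannot be defined over the constants, and $N$ distinct points of $X-X$ that are $2$-bounded on simple factors. This contradicts Corollary \ref{finite}(b).

For curves over $\Qbar$ the second statement follows from the first. Let $X$ be a non-hyperelliptic complex curve that cannot be defined over $\Qbar$. It is defined over an algebraically closed field of finite transcendence degree, which we embed in a differentially closed field with constants $\Qbar$. By Torelli's theorem its jacobian cannot be defined over the constants. All characters vanish on torsion points, so by Corollary \ref{finite}(b) there are at most $g^c$ torsion points on $X-X$. Each point of a non-trivial packet is the first member of a pair with torsion difference, and the theorem follows.
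\end{proof}

\begin{remark}
The proof needs the abelian variety to move. It says nothing about a single abelian variety over $\Qbar$, where the group $G$ contains all constant points. This is the origin of the exceptional sets in Theorems A and B.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bp} M. Baker, B. Poonen, \emph{Torsion packets on curves}. Compositio Math. 127 (2001), 109--116.

\bibitem{bi} G. Binyamini, \emph{Bezout-type theorems for differential fields}. Compositio Math. 153 (2017), 867--888.

\bibitem{bu1} A. Buium, \emph{Intersections in jet spaces and a conjecture of S. Lang}. Ann. of Math. 136 (1992), 557--567.

\bibitem{bu2} A. Buium, \emph{Effective bound for the geometric Lang conjecture}. Duke Math. J. 71 (1993), 475--499.

\bibitem{bu3} A. Buium, \emph{Differential algebra and Diophantine geometry}. Hermann, Paris, 1994.

\bibitem{ci} Z. Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}. Invent. Math. 183 (2011), 517--562.

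\bibitem{dm} L. DeMarco, N. M. Mavraki, \emph{Elliptic surfaces and intersections of adelic $\mathbb{R}$-divisors}. J. Eur. Math. Soc. 26 (2024).

\bibitem{dgh} V. Dimitrov, Z. Gao, P. Habegger, \emph{Uniformity in Mordell-Lang for curves}. Ann. of Math. 194 (2021), 237--298.

\bibitem{ggk} Z. Gao, T. Ge, L. K\"uhne, \emph{The uniform Mordell-Lang conjecture}. arXiv:2105.15085.

\bibitem{hr} E. Hrushovski, \emph{The Mordell-Lang conjecture for function fields}. J. Amer. Math. Soc. 9 (1996), 667--690.

\bibitem{hp} E. Hrushovski, A. Pillay, \emph{Effective bounds for the number of transcendental points on subvarieties of semi-abelian varieties}. Amer. J. Math. 122 (2000), 439--450.

\bibitem{dj1} R. de Jong, \emph{Symmetric roots and admissible pairing}. Trans. Amer. Math. Soc. 363 (2011), 4263--4283.

\bibitem{dj2} R. de Jong, \emph{N\'eron-Tate heights of cycles on jacobians}. J. Algebraic Geom. 27 (2018), 339--381.

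\bibitem{ku1} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}. arXiv:2101.10272.

\bibitem{ku2} L. K\"uhne, \emph{The relative Bogomolov conjecture for fibered products of elliptic curves}. J. reine angew. Math. 795 (2023).

\bibitem{lsw} N. Looper, J. Silverman, R. Wilms, \emph{A uniform quantitative Manin-Mumford theorem for curves over function fields}. arXiv:2101.04593.

\bibitem{ma} Yu. I. Manin, \emph{Rational points on algebraic curves over function fields}. Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963), 1395--1440.

\bibitem{pz} A. Pillay, M. Ziegler, \emph{Jet spaces of varieties over differential and difference fields}. Selecta Math. 9 (2003), 579--599.

\bibitem{ra} Z. Ran, \emph{On subvarieties of abelian varieties}. Invent. Math. 62 (1981), 459--479.

\bibitem{wi} R. Wilms, \emph{A uniform lower bound for the Zhang-Kawazumi invariant and applications to the Bogomolov conjecture}. arXiv:2609.35736.

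\bibitem{yyz} J. Yu, X. Yuan, S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}. arXiv:2602.01820.

\bibitem{yz} X. Yuan, S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}. arXiv:2105.13587.

\bibitem{zh} S.-W. Zhang, \emph{Gross-Schoen cycles and dualising sheaves}. Invent. Math. 179 (2010), 1--73.

\end{thebibliography}
\end{document}
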